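\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbf}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\numberwithin{equation}{section}

\title[Strichartz estimates for defocusing waves on the line]{Global Strichartz estimates for one-dimensional defocusing wave and Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $(\partial_t^2-\partial_x^2)u+|u|^{p-1}u=0$ on the line for $p>1$. Although free waves in one dimension do not decay, we prove that every finite-energy solution satisfies $\iint|u|^{2p+2}\,dx\,dt\lesssim E^2-P^2$, where $E$ is the energy and $P$ the momentum. The exponent and the dependence on the energy are optimal. We also show that the defocusing cubic Klein-Gordon equation obeys the $L^6$ Strichartz bound for arbitrarily large data in the energy space. As an application we obtain averaged decay of the amplitude at a polynomial rate, uniformly on bounded sets of the energy space.
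\end{abstract}

\maketitle

\section{Introduction}

\noindent Global spacetime bounds are the standard way of expressing that a wave disperses. For free waves in two or more space dimensions they go back to Strichartz \cite{Str77}, and much of the long-time theory of nonlinear wave equations consists in transferring them from the linear to the nonlinear flow. On the line there is nothing to transfer. A free wave is a sum of two profiles that travel without changing shape, and it belongs to $L^q_tL^r_x$ with $q<\infty$ only if it vanishes. Donninger and Glogi\'c \cite{DonGlo20} showed that this obstruction disappears on hyperboloidal slices, through whose ends the profiles escape. They used the resulting estimates to prove the asymptotic stability of a Yang-Mills field on a wormhole under small odd perturbations. Their Lebesgue norms carry the weight $\cosh(x)^{-2}$, so the method is suited to nonlinearities that are localized in space.

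This leaves open the translation-invariant field theories, the simplest of which is
\begin{equation}
  \label{eq:NLW}
  (\partial_t^2-\partial_x^2)u+|u|^{p-1}u=0,\qquad p>1.
\end{equation}
Here the nonlinearity is not a perturbation, even for small data. Lindblad and Tao \cite{LinTao12} discovered that it forces decay: for every finite-energy solution, the time averages of $\|u(t,\cdot)\|_{L^\infty(\R)}$ tend to zero. Their proof uses a quantitative form of Rademacher's theorem and gives an extremely slow rate. Wei and Yang \cite{WeiYan21} proved that $\|u(t,\cdot)\|_{L^\infty(\R)}$ itself tends to zero, and they obtained a polynomial rate for data in a weighted energy space. On the unweighted energy space, a uniform rate at fixed times is ruled out by time translation invariance. The natural quantitative statement is then a global spacetime bound in terms of the energy. To our knowledge, no such bound was known for any $p$.

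If a mass term is added, the linear flow disperses and satisfies an $L^6_{t,x}$ estimate. For a cubic nonlinearity, however, the dispersion is too weak for scattering, and even small localized solutions acquire a logarithmic phase correction \cite{Del01}. See \cite{LinSof15, Ste16, KowMarMun17} for the difficulties that this causes in related models. For large data in the energy space, Nakanishi \cite{Nak99} proved scattering when $p>5$. In the case of the Schr\"odinger equation, lower powers are accessible through the interaction Morawetz inequality of \cite{CKSTT04}. Its one-dimensional form \cite{ColGriTzi09, PlaVeg09} bounds $\iint|u|^{p+3}$ by the mass and the energy. Ifrim and Tataru \cite{IfrTat23} proved an $L^6$ bound for small, nonlocalized solutions of a large class of cubic defocusing flows, and they conjectured that such behavior is general. We are not aware of a large-data counterpart for the Klein-Gordon equation.

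In this paper we prove unweighted global Strichartz estimates for both equations and for all data of finite energy. The starting point is the Airy potential $\Phi$ of the energy-momentum tensor, whose gradient takes values in a rectangle of area $\frac14(E^2-P^2)$. If the tensor were positive, $\Phi$ would be convex and $\int\det D^2\Phi$ would be bounded by this area. This is the two-dimensional case of Serre's compensated integrability \cite{Ser18}, and it is closely related to the div-curl lemma \cite{Tar79}. For a scalar field with potential energy density $F$, the pressure has no sign. In fact, in null coordinates,
\[ \det D^2\Phi=\tfrac14\left[(\partial_tu)^2-(\partial_xu)^2\right]^2-F(u)^2, \]
so the quantity that we want to bound appears with the wrong sign.

The virial identity, which also plays a role in \cite{LinTao12}, makes the pressure positive on average. This works only on regions that are larger than the local period of oscillation, and the size and the Lorentz frame of such a region change from point to point with the solution. The new idea is to let a minimization problem choose the region. We average $\Phi$ over a null rectangle, add a penalty that depends on the area, and minimize over the two side lengths. The resulting function $\Psi$ turns out to be exactly convex, its gradient lies in the same rectangle as $\nabla\Phi$, and $\det D^2\Psi$ controls the solution.

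\subsection{Main results}
The argument applies to a class of defocusing nonlinearities.

\begin{definition}
  \label{def:N}
  Let $p>1$ and $c_0>0$. We denote by $\mc N(p,c_0)$ the set of all $N\in C^2(\R)$ that satisfy
  \[ N(u)\geq c_0|u|^{p+1},\qquad uN'(u)\geq (2+c_0)N(u) \]
  for all $u\in\R$.
\end{definition}

The main example is $N(u)=\frac{1}{p+1}|u|^{p+1}$. For $m\geq 0$ and $N\in\mc N(p,c_0)$, we study the initial value problem
\begin{equation}
  \label{eq:main}
  \begin{cases}
    (\partial_t^2-\partial_x^2)u+mu+N'(u)=0 & (t,x)\in\R\times\R \\
    u=f,\qquad \partial_tu=g & (t,x)\in\{0\}\times\R
  \end{cases}
\end{equation}
for a real-valued function $u$. We set $F(u):=\frac m2u^2+N(u)$ and define the \emph{energy} and the \emph{momentum} by
\[ E:=\int_\R\left[\tfrac12g^2+\tfrac12(f')^2+F(f)\right]dx,\qquad P:=-\int_\R gf'\,dx. \]
It is classical that data $(f,g)\in H^1_{\mathrm{loc}}(\R)\times L^2(\R)$ with $E<\infty$ give rise to a unique global solution, that $E$ and $P$ are conserved, and that the solution is of class $C^2$ if $f,g\in C_c^\infty(\R)$. We call these solutions \emph{finite-energy solutions}. They are continuous and bounded, since
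\begin{equation}
  \label{eq:Linfty}
  \|u(t,\cdot)\|_{L^\infty(\R)}^{\frac{p+3}{2}}\lesssim\int_\R|u|^{\frac{p+1}{2}}|\partial_xu|\,dx\lesssim E.
\end{equation}
Unless stated otherwise, constants depend only on $p$ and $c_0$.

\begin{theorem}
  \label{thm:main}
  Let $p>1$ and $c_0>0$. Then there exists a constant $C>0$ such that the following holds for every $N\in\mc N(p,c_0)$ and every finite-energy solution $u$ of Eq.~\eqref{eq:main}.
  \begin{enumerate}
  \item If $m=0$, then
    \[ \iint_{\R^2}|u|^{2p+2}\,dx\,dt\leq C(E^2-P^2). \]
  \item If $m>0$ and $p\leq 3$, then
    \[ \iint_{\R^2}\left(|u|^{2p+2}+m|u|^{p+3}\right)dx\,dt\leq C(E^2-P^2). \]
  \item If $m=1$ and $3<p<5$, then, with $q_p:=\frac{4(p+3)}{5-p}$,
    \[ \iint_{\R^2}\min\left\{|u|^{2p+2},|u|^{q_p}\right\}dx\,dt\leq C(E^2-P^2). \]
  \end{enumerate}
\end{theorem}

\begin{remark}
  Both sides of these estimates are Lorentz invariant. For Eq.~\eqref{eq:NLW}, the estimate in (1) is also scale invariant. Neither the exponent $2p+2$ nor the quadratic dependence on the energy can be lowered, see Proposition \ref{prop:range}.
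\end{remark}

\begin{remark}
  For the cubic Klein-Gordon equation $(\partial_t^2-\partial_x^2)u+u+u^3=0$, part (2) yields
  \[ \|u\|_{L^6(\R^2)}\lesssim E^{\frac13}. \]
  The exponent $6$ is the smallest one for which the linear flow satisfies such an estimate, and for $p<3$ part (2) goes beyond the linear range. The case $p=3$ also covers the sinh-Gordon equation, for which $N(u)=\cosh u-1-\frac12u^2$.
\end{remark}

\begin{remark}
  We do not expect the exponent $q_p$ to be optimal, and the massive case with $p\geq5$ is not covered. A sign condition as in Definition \ref{def:N} is needed, as the breathers of the sine-Gordon equation show.
\end{remark}

\section{Application: Asymptotics of finite-energy solutions}

\noindent Before turning to the proof, we draw some consequences from Theorem \ref{thm:main}.

\subsection{Decay of the amplitude}
The first result provides a polynomial rate in the theorem of Lindblad and Tao and extends it to the massive case.

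\begin{theorem}
  \label{thm:decay}
  Let $u$ be a finite-energy solution of Eq.~\eqref{eq:main}. If $m=0$ or $p\leq3$, then
  \[ \int_\R\|u(t,\cdot)\|_{L^\infty(\R)}^{2p+4}\,dt\lesssim E^3, \]
  and consequently, for all $t_0\in\R$ and $T>0$,
  \[ \frac1T\int_{t_0}^{t_0+T}\|u(t,\cdot)\|_{L^\infty(\R)}\,dt\lesssim\left(\frac{E^3}{T}\right)^{\frac{1}{2p+4}}. \]
  If $m=0$ or $p<5$, then $\|u(t,\cdot)\|_{L^\infty(\R)}\to0$ as $|t|\to\infty$.
\end{theorem}

\begin{proof}
  For $r\geq2$, the fundamental theorem of calculus and Cauchy-Schwarz yield
  \begin{equation}
    \label{eq:sup}
    \|u(t,\cdot)\|_{L^\infty(\R)}^{r+2}\leq\left(\tfrac r2+1\right)^2\|\partial_xu(t,\cdot)\|_{L^2(\R)}^2\int_\R|u(t,x)|^r\,dx.
  \end{equation}
  With $r=2p+2$, the first claim follows from Theorem \ref{thm:main} and the second one from H\"older's inequality.

  If $m>0$ and $3<p<5$, we may assume $m=1$ by passing to $m^{-\frac{1}{p-1}}u(m^{-\frac12}t,m^{-\frac12}x)$, which solves an equation with nonlinearity in the same class $\mc N(p,c_0)$. Since $q_p\geq2p+2$ and $u$ is bounded, Theorem \ref{thm:main} gives $u\in L^{q_p}(\R^2)$. Thus, in all cases, Eq.~\eqref{eq:sup} shows that some power of $\|u(t,\cdot)\|_{L^\infty(\R)}$ is integrable in $t$. This function is uniformly continuous because $w:=u(t,\cdot)-u(t',\cdot)$ satisfies
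  \[ \|w\|_{L^\infty(\R)}^2\leq2\|w\|_{L^2(\R)}\|w'\|_{L^2(\R)}\lesssim E|t-t'|. \]
  Hence it tends to zero.
\end{proof}

\subsection{The range of exponents}
For the pure power equation we can determine all admissible mixed norms in which the time exponent is at least as large as the space exponent.

\begin{proposition}
  \label{prop:range}
  Let $1\leq r\leq q\leq\infty$. Then $\|u\|_{L^q(\R)L^r(\R)}$ is bounded on the set of solutions of Eq.~\eqref{eq:NLW} with $E\leq1$ if and only if
  \[ \frac1q+\frac1r\leq\frac{1}{p+1}. \]
  Furthermore, there exist solutions with arbitrarily large energy and $\iint|u|^{2p+2}\gtrsim E^2$.
\end{proposition}

\begin{proof}
  The conservation of energy, Eq.~\eqref{eq:Linfty}, and Theorem \ref{thm:main} give the bound for
  \[ \left(\tfrac1q,\tfrac1r\right)\in\left\{\left(0,\tfrac{1}{p+1}\right),\ (0,0),\ \left(\tfrac{1}{2p+2},\tfrac{1}{2p+2}\right)\right\}. \]
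  By H\"older's inequality it holds on the convex hull of these points, which is the stated range.

  Conversely, for $L\geq1$ take $g=0$ and $f(x)=\min\{1,\max\{0,L+1-|x|\}\}$. Then $E\simeq L$. By finite speed of propagation, $u$ agrees on $[0,\frac L2]\times[-\frac L2,\frac L2]$ with the periodic solution of $h''+|h|^{p-1}h=0$, $h(0)=1$, $h'(0)=0$. Thus, $\|u\|_{L^q(\R)L^r(\R)}\gtrsim L^\gamma$ with $\gamma:=\frac1q+\frac1r$, where the constant may depend on $q$ and $r$. The case $q=r=2p+2$ is the last claim.

  Now set $a:=\frac{2}{p-1}$ and $\lambda:=E^{-\frac{1}{2a+1}}$. The solution $\lambda^au(\lambda t,\lambda x)$ has energy $1$, and its norm is bounded below by a multiple of
  \[ \lambda^{a-\gamma}L^\gamma\simeq L^{\frac{(2a+2)\gamma-a}{2a+1}}. \]
  This is unbounded as $L\to\infty$ unless $\gamma\leq\frac{a}{2a+2}=\frac{1}{p+1}$.
\end{proof}

\section{The stress potential}

\noindent The rest of the paper is devoted to the proof of Theorem \ref{thm:main}. We assume throughout that $m=0$ or $p<5$, and we set
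\[ a:=\frac{2}{p-1}. \]
Note that $\frac{p+1}{2}a=a+1=\frac{p+1}{p-1}$, and that $a>\frac12$ if $m>0$.

\subsection{Reduction to classical solutions}

\begin{lemma}
  It suffices to prove Theorem \ref{thm:main} for nontrivial data $f,g\in C_c^\infty(\R)$.
\end{lemma}

\begin{proof}
  Let $(f,g)$ have finite energy. Let $\zeta\in C_c^\infty(\R)$ take values in $[0,1]$ and equal $1$ near the origin, and set $\zeta_k(x):=\zeta(x/k)$. Since $f$ is bounded, $\|\zeta_k'f\|_{L^2(\R)}\to0$, and since $uF'(u)\geq0$, we have $F(\zeta_kf)\leq F(f)$. Mollifying $(\zeta_kf,\zeta_kg)$, we obtain data $f_k,g_k\in C_c^\infty(\R)$ such that $f_k\to f$ locally uniformly, $g_k\to g$ in $L^2(\R)$, and the energies and momenta converge to $E$ and $P$. The corresponding solutions are uniformly bounded by Eq.~\eqref{eq:Linfty}. By d'Alembert's formula and Gronwall's inequality, they converge to $u$ locally uniformly, and Fatou's lemma finishes the proof.
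\end{proof}

\subsection{Null coordinates}
Let $u$ be the solution with such data. We regard it as a function of
\[ z=(z_1,z_2):=\left(\tfrac{t-x}{2},\tfrac{t+x}{2}\right). \]
Then $\partial_1=\partial_t-\partial_x$, $\partial_2=\partial_t+\partial_x$, $dx\,dt=2\,dz$, and the equation reads
\begin{equation}
  \label{eq:null}
  \partial_1\partial_2u+F'(u)=0.
\end{equation}
We often write $F$ and $N$ for $F(u)$ and $N(u)$. The conservation laws for energy and momentum take the form
\begin{equation}
  \label{eq:cons}
  \partial_2\left[\tfrac12(\partial_1u)^2\right]+\partial_1F=0,\qquad
  \partial_1\left[\tfrac12(\partial_2u)^2\right]+\partial_2F=0.
\end{equation}

\begin{lemma}
  \label{lem:Phi}
  There exists a function $\Phi\in C^3(\R^2)$ such that
  \begin{equation}
    \label{eq:Phi}
    \partial_1^2\Phi=\tfrac12(\partial_1u)^2,\qquad \partial_1\partial_2\Phi=-F,\qquad \partial_2^2\Phi=\tfrac12(\partial_2u)^2.
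  \end{equation}
  Its gradient takes values in a rectangle of area $\frac14(E^2-P^2)$. Furthermore, $\Phi$ is not affine on any line parallel to a coordinate axis.
\end{lemma}

\begin{proof}
  The existence of $\Phi$ follows from Eq.~\eqref{eq:cons} and two applications of the Poincar\'e lemma. For some $L>0$, $u$ vanishes on the two regions $\pm x>L+|t|$, so $\nabla\Phi$ is constant on each of them. Since $\partial_x=\frac12(\partial_2-\partial_1)$, we have
  \[ -\partial_x\partial_1\Phi=\tfrac12\left[\tfrac12(\partial_1u)^2+F\right]\geq0,\qquad
     \partial_x\partial_2\Phi=\tfrac12\left[\tfrac12(\partial_2u)^2+F\right]\geq0. \]
  Thus, $\partial_j\Phi$ stays between its two constant values. These differ by $\frac12(E+P)$ for $j=1$ and by $\frac12(E-P)$ for $j=2$.

  Suppose that $\partial_1\Phi(\cdot,c)$ equals a constant $k$ for some $c\in\R$. For any $c'\in\R$, the function
  \[ z_1\mapsto k-\partial_1\Phi(z_1,c')=\int_c^{c'}F(u(z_1,z_2))\,dz_2 \]
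  is monotone because $\partial_1^2\Phi\geq0$. It is integrable over $\R$ because $\int_\R F\,dz_1$ is bounded by the oscillation of $\partial_2\Phi$. Hence it vanishes. Since $c'$ was arbitrary, $u=0$, which we have excluded. Lines in the other direction are treated in the same way.
\end{proof}

We will rescale the equation and the solution together, so we record the properties that are used below.

\begin{definition}
  A \emph{configuration} consists of $m\geq0$, $N\in\mc N(p,c_0)$, a solution $u\in C^2(\R^2)$ of Eq.~\eqref{eq:null}, and a function $\Phi\in C^3(\R^2)$ that satisfies Eq.~\eqref{eq:Phi} and is not affine on any line parallel to a coordinate axis. As before, we require $m=0$ or $p<5$.
\end{definition}

\section{The convex potential}

\noindent By Eq.~\eqref{eq:Phi}, $\Phi$ is convex in each variable separately. In this section we replace it by a function that is convex in both variables jointly.

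\subsection{Averages over null rectangles}
Let $n$ be the smallest integer with $n\geq a+2$, and let $\varphi$ be the probability density on $[-1,1]$ that is proportional to $(1-s^2)^n$. We write $S_r:=[-r,r]^2$ and
\[ \av{h}:=\int_{S_1}h(y)\varphi(y_1)\varphi(y_2)\,dy,\qquad \omega_j:=1-y_j^2,\qquad \kappa:=\frac{1}{2n+2}. \]
Since $\kappa[(1-s^2)\varphi(s)]'=-s\varphi(s)$, an integration by parts gives
\begin{equation}
  \label{eq:ibp}
  \av{y_jh}=\kappa\av{\omega_j\partial_jh}.
\end{equation}
For $\delta\in(0,\infty)^2$ and $y\in\R^2$ we set $\delta y:=(\delta_1y_1,\delta_2y_2)$, and we write $\mb 1:=(1,1)$.

\begin{definition}
  \label{def:W}
  Let $K\geq1$. For a given configuration and $\sigma>0$, we set
  \[ R(\sigma):=K\sigma^{-a}(1+m\sigma),\qquad \Pi(\sigma):=-\int_1^\sigma R(s)\frac{ds}{s}, \]
  and for $(z,\delta)\in\R^2\times(0,\infty)^2$ we define
  \[ W(z,\delta):=\av{\Phi(z+\delta y)}+\Pi(\delta_1\delta_2). \]
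  The configuration is called \emph{normalized} if $\mb 1$ is a critical point of $W(0,\cdot)$.
\end{definition}

The constant $K$ will be fixed in Proposition \ref{prop:Hess}. By Eqs.~\eqref{eq:ibp} and \eqref{eq:Phi}, a configuration is normalized if and only if
\begin{equation}
  \label{eq:crit}
  \tfrac\kappa2\av{\omega_1(\partial_1u)^2}=\tfrac\kappa2\av{\omega_2(\partial_2u)^2}=R(1)=K(1+m).
\end{equation}
The penalty $\Pi$ is chosen to be compatible with scaling and Lorentz boosts.

\begin{lemma}[Rescaling]
  \label{lem:scale}
  Let $(z,\delta)\in\R^2\times(0,\infty)^2$ and $\sigma:=\delta_1\delta_2$. For a given configuration,
  \begin{align*}
    \widetilde m&:=\sigma m, & \widetilde N(v)&:=\sigma^{a+1}N(\sigma^{-\frac a2}v), \\
    \widetilde u(y)&:=\sigma^{\frac a2}u(z+\delta y), & \widetilde\Phi(y)&:=\sigma^a\Phi(z+\delta y)
  \end{align*}
  is again a configuration, with the same $p$ and $c_0$. The associated function $\widetilde W$ is
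  \[ \widetilde W(z',\delta')=\sigma^a\left[W(z+\delta z',\delta\delta')-\Pi(\sigma)\right]. \]
  In particular, the new configuration is normalized if $\delta$ is a critical point of $W(z,\cdot)$.
\end{lemma}

\begin{proof}
  We have $\widetilde N\in\mc N(p,c_0)$ since $\frac{p+1}{2}a=a+1$. Furthermore, $\widetilde F(\widetilde u)=\sigma^{a+1}F(u)$ and $\widetilde F'(\widetilde u)=\sigma^{\frac a2+1}F'(u)$, so Eqs.~\eqref{eq:null} and \eqref{eq:Phi} are preserved. The formula for $\widetilde W$ follows from $\sigma^aR(\sigma s)=Ks^{-a}(1+\widetilde ms)$.
\end{proof}

\subsection{The virial inequality}
The defocusing nature of the equation enters through the next lemma. Its error term is independent of the solution, the mass, and $K$.

\begin{lemma}
  \label{lem:virial}
  Let $\Lambda>0$ and $\rho_1,\rho_2\geq0$. Suppose that $\chi_j=\chi_j(y_j)$, $j\in\{1,2\}$, are of class $C^1$ on $(-1,1)$ and satisfy
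  \[ 0\leq\chi_j\leq\Lambda\rho_j,\qquad |\chi_j'|\leq\Lambda\frac{\chi_j}{\omega_j}. \]
  Then there exists a constant $C=C(p,c_0,\Lambda)$ such that, for every configuration,
  \[ \av{\chi_1\chi_2\left(\partial_1u\,\partial_2u-2F\right)}\geq\tfrac{c_0}{2}\av{\chi_1\chi_2N}-C\rho_1\rho_2. \]
\end{lemma}

\begin{proof}
  By Eq.~\eqref{eq:null} and Definition \ref{def:N},
  \[ \partial_1u\,\partial_2u-2F=\tfrac12\partial_1\partial_2(u^2)+uN'(u)-2N\geq\tfrac12\partial_1\partial_2(u^2)+c_0N. \]
  The functions $\chi_j\varphi$, extended by zero, belong to $C^1(\R)$, and $|(\chi_j\varphi)'|\leq(\Lambda+2n)\chi_j\varphi/\omega_j$. Integrating by parts once in each variable and using Young's inequality, we find
  \[ \left|\av{\chi_1\chi_2\partial_1\partial_2(u^2)}\right|\leq(\Lambda+2n)^2\av{\frac{\chi_1\chi_2u^2}{\omega_1\omega_2}}
     \leq c_0^2\av{\chi_1\chi_2|u|^{p+1}}+C\av{\frac{\chi_1\chi_2}{(\omega_1\omega_2)^{a+1}}}. \]
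  The first term on the right is at most $c_0\av{\chi_1\chi_2N}$. The second one is bounded by a multiple of $\rho_1\rho_2$ since $n\geq a+1$.
\end{proof}

\subsection{The Hessian at a critical point}
Consider a normalized configuration. For $A,\alpha\in\R^2$ we set
\[ Q(A,\alpha):=\frac{d^2}{d\tau^2}W(\tau A,\mb 1+\tau\alpha)\Big|_{\tau=0},\qquad \ell_j:=A_j+\alpha_jy_j. \]
Eq.~\eqref{eq:Phi}, together with $\Pi'(1)=-R(1)$ and $\Pi''(1)=R(1)-R'(1)$, gives
\begin{equation}
  \label{eq:Q}
  Q(A,\alpha)=\av{\tfrac12\ell_1^2(\partial_1u)^2+\tfrac12\ell_2^2(\partial_2u)^2-2\ell_1\ell_2F}+R(1)|\alpha|^2-R'(1)(\alpha_1+\alpha_2)^2.
\end{equation}
We have $R'(1)=K[-a+(1-a)m]$. If $m=0$ or $a\geq1$, this is negative and we set $\vartheta:=1$. Otherwise $R'(1)\leq(1-a)R(1)$ and we set $\vartheta:=2a-1$, which is positive. In both cases, the last two terms in Eq.~\eqref{eq:Q} add up to at least $\vartheta R(1)|\alpha|^2$.

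The functions $\ell_j$ may vanish inside the square, so they cannot serve as weights in Lemma \ref{lem:virial}. We use instead
\begin{equation}
  \label{eq:chi}
  \chi_j:=\left(\ell_j^2+\tfrac12\vartheta\kappa\alpha_j^2\omega_j\right)^{\frac12},\qquad \rho_j:=\left(A_j^2+\alpha_j^2\right)^{\frac12},\qquad
  Z:=\chi_1\partial_1-\chi_2\partial_2.
\end{equation}
Since $A_j^2\leq2\ell_j^2+2\alpha_j^2$ and $|\chi_j\chi_j'|\lesssim\rho_j^2$ on $(-1,1)$, we have
\begin{equation}
  \label{eq:chibounds}
  \rho_j^2\omega_j\lesssim\chi_j^2\leq4\rho_j^2,\qquad |\chi_j'|\lesssim\frac{\chi_j}{\omega_j}.
\end{equation}
The following proposition is the heart of the paper.

\begin{proposition}
  \label{prop:Hess}
  There exists a $K=K(p,c_0)\geq1$ such that for every normalized configuration and all $A,\alpha\in\R^2$,
  \begin{equation}
    \label{eq:Hess}
    Q(A,\alpha)\gtrsim|A|^2+(1+m)|\alpha|^2+\av{(Zu)^2}.
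  \end{equation}
  Furthermore, if $A=(1,0)$ or $A=(0,1)$, then $Q(A,\alpha)\gtrsim1+m$ for all $\alpha\in\R^2$.
\end{proposition}

\begin{proof}
  In this proof, $c$ and $C$ denote positive constants that are independent of $K$. We write $\rho^2:=\rho_1^2+\rho_2^2$. By Eq.~\eqref{eq:crit},
  \[ \tfrac12\vartheta R(1)\alpha_j^2=\tfrac14\vartheta\kappa\alpha_j^2\av{\omega_j(\partial_ju)^2}. \]
  Thus, half of the contribution of the penalty suffices to replace $\ell_j^2$ by $\chi_j^2$ in Eq.~\eqref{eq:Q}. Since $F\geq0$ and $|\ell_j|\leq\chi_j$, we obtain $Q\geq\frac12\vartheta R(1)|\alpha|^2+Q_1$, where
  \[ Q_1:=\av{\tfrac12\chi_1^2(\partial_1u)^2+\tfrac12\chi_2^2(\partial_2u)^2-2\chi_1\chi_2F}. \]
  We estimate $Q_1$ in two ways. First, we complete the square and apply Lemma \ref{lem:virial}, which is possible by Eq.~\eqref{eq:chibounds}. This yields
  \begin{equation}
    \label{eq:first}
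    \begin{split}
    Q_1&=\tfrac12\av{(Zu)^2}+\av{\chi_1\chi_2(\partial_1u\,\partial_2u-2F)} \\
    &\geq\tfrac12\av{(Zu)^2}+\tfrac{c_0}{2}\av{\chi_1\chi_2N}-C\rho^2.
    \end{split}
  \end{equation}
  Second, Eqs.~\eqref{eq:chibounds} and \eqref{eq:crit} give $\av{\chi_j^2(\partial_ju)^2}\geq cK(1+m)\rho_j^2$. Moreover, $F\leq C(1+m)(1+N)$ since $u^2\leq1+N/c_0$. Hence,
  \begin{equation}
    \label{eq:second}
    Q_1\geq(1+m)\left[cK\rho^2-C\rho^2-C\av{\chi_1\chi_2N}\right].
  \end{equation}
  Eq.~\eqref{eq:first} implies $\av{\chi_1\chi_2N}\leq C(Q_1+\rho^2)$. Inserting this into Eq.~\eqref{eq:second}, we find
  \[ \left[1+C(1+m)\right]Q_1\geq(1+m)(cK-C)\rho^2. \]
  If $K$ is sufficiently large, independently of $m$, it follows that $Q_1\geq\rho^2$. Then Eq.~\eqref{eq:first} also gives $\av{(Zu)^2}\leq CQ_1$, and Eq.~\eqref{eq:Hess} follows.

  For the second statement, we may assume $A=(1,0)$ by symmetry. We set
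  \[ X:=\av{\omega_2(\partial_1u)^2},\qquad Y:=\av{\omega_1(\partial_1u)^2}=\av{\omega_2(\partial_2u)^2}=2\kappa^{-1}K(1+m) \]
  and claim that $X\geq\frac{1}{16}Y$. Using Eq.~\eqref{eq:ibp} in $y_2$, then Eq.~\eqref{eq:cons}, and then Eq.~\eqref{eq:ibp} in $y_1$, we obtain
  \begin{align*}
    \tfrac12\av{\omega_1y_2^2(\partial_1u)^2}
    &=\tfrac\kappa2\av{\omega_1\omega_2(\partial_1u)^2}-\kappa\av{\omega_1\omega_2y_2\partial_1F} \\
    &=\tfrac\kappa2\av{\omega_1\omega_2(\partial_1u)^2}-\av{y_1y_2\omega_2F}.
  \end{align*}
  Since $y_2^2+\omega_2=1$, this implies $\frac12Y\leq X+\av{\omega_2F}$. Lemma \ref{lem:virial} with the weights $1$ and $\omega_2$ gives $2\av{\omega_2F}\leq\sqrt{XY}+C$. Thus, for $K$ sufficiently large,
  \[ \tfrac14Y\leq X+\tfrac12\sqrt{XY}, \]
  and the claim follows.

  If $|\alpha|\geq\frac{1}{40}$, the bound $Q\gtrsim1+m$ is contained in Eq.~\eqref{eq:Hess}. If $|\alpha|\leq\frac{1}{40}$, we have $\chi_1\geq\frac12$ and $\chi_2\leq\frac{1}{20}$, and therefore
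  \[ \av{(Zu)^2}^{\frac12}\geq\av{\omega_2(Zu)^2}^{\frac12}\geq\tfrac12\sqrt X-\tfrac{1}{20}\sqrt Y\geq\left(\tfrac18-\tfrac{1}{20}\right)\sqrt Y. \]
  Another application of Eq.~\eqref{eq:Hess} finishes the proof.
\end{proof}

From now on, $K$ is fixed as in Proposition \ref{prop:Hess}.

\subsection{Construction of the convex potential}

\begin{theorem}
  \label{thm:Psi}
  For every configuration and every $z\in\R^2$, the function $W(z,\cdot)$ has exactly one critical point $\delta(z)$, which is its global minimum. The map $z\mapsto\delta(z)$ is of class $C^1$, and
  \[ \Psi(z):=W(z,\delta(z))=\min_{\delta}W(z,\delta) \]
  is a $C^2$ function with positive definite Hessian and gradient
  \begin{equation}
    \label{eq:gradPsi}
    \nabla\Psi(z)=\av{(\nabla\Phi)(z+\delta(z)y)}.
  \end{equation}
  If the configuration is normalized, then $\delta(0)=\mb 1$ and
  \begin{equation}
    \label{eq:Schur}
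    A\cdot D^2\Psi(0)A=\min_{\alpha\in\R^2}Q(A,\alpha).
  \end{equation}
\end{theorem}

\begin{proof}
  Fix $z$. By the separate convexity of $\Phi$ and Jensen's inequality,
  \begin{equation}
    \label{eq:Jensen}
    \av{\Phi(z+\delta y)}\geq\int_{-1}^1\Phi(z_1+\delta_1s,z_2)\varphi(s)\,ds\geq\Phi(z).
  \end{equation}
  The middle term is an even and convex function of $\delta_1$. It is not constant because $\Phi(\cdot,z_2)$ is not affine, so it grows at least linearly. The same applies to $\delta_2$. Consequently, $\av{\Phi(z+\delta y)}\geq c|\delta|-C$, with constants that depend on $z$ and on the configuration.

  On the other hand, $\Pi(\sigma)\to\infty$ as $\sigma\to0$. We also have $\Pi(\sigma)=o(\sqrt\sigma)$ as $\sigma\to\infty$, since $m=0$ or $a>\frac12$. Thus, $W(z,\cdot)$ is coercive as a function of $(\log\delta_1,\log\delta_2)\in\R^2$ and attains its minimum.

  By Lemma \ref{lem:scale} and Proposition \ref{prop:Hess}, the full Hessian of $W$ in $(z,\delta)$ is positive definite whenever $\delta$ is a critical point of $W(z,\cdot)$. In particular, every critical point of $W(z,\cdot)$ is a strict local minimum. According to the finite-dimensional mountain pass theorem (see e.g.~\cite{Str08}, Chapter II, Theorem 1.1), a coercive $C^1$ function on $\R^2$ with two distinct strict local minima has a critical point that is not a strict local minimum. Hence the critical point is unique.

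  The implicit function theorem now shows that $\delta$ is of class $C^1$. We have $\nabla\Psi(z)=(\nabla_zW)(z,\delta(z))$, which is Eq.~\eqref{eq:gradPsi}. Differentiating once more, we obtain
  \[ D^2\Psi=W_{zz}-W_{z\delta}W_{\delta\delta}^{-1}W_{\delta z}. \]
  This is the Schur complement of a positive definite matrix. It is therefore positive definite and is given by Eq.~\eqref{eq:Schur} in the normalized case.
\end{proof}

\begin{corollary}
  \label{cor:MA}
  For the configuration from Lemma \ref{lem:Phi}, we have
  \[ \int_{\R^2}\det D^2\Psi(z)\,dz\leq\tfrac14(E^2-P^2). \]
\end{corollary}

\begin{proof}
  The map $\nabla\Psi$ is injective by strict convexity, so the integral equals the area of its image. By Eq.~\eqref{eq:gradPsi}, the image is contained in the rectangle from Lemma \ref{lem:Phi}.
\end{proof}

We write $\sigma(z):=\delta_1(z)\delta_2(z)$. If Lemma \ref{lem:scale} is applied at $(z,\delta(z))$, the new configuration is normalized, and with $\delta=\delta(z)$ and $\sigma=\sigma(z)$ we have
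\begin{equation}
  \label{eq:scalePsi}
  \widetilde\Psi(y)=\sigma^a\left[\Psi(z+\delta y)-\Pi(\sigma)\right],\qquad
  \widetilde\delta_j(y)=\frac{\delta_j(z+\delta y)}{\delta_j(z)}.
\end{equation}
We refer to this as \emph{normalizing at $z$}.

\begin{corollary}
  \label{cor:lower}
  For every configuration, every $z\in\R^2$, and $j\in\{1,2\}$,
  \[ \partial_j^2\Psi(z)\gtrsim\frac{R(\sigma(z))}{\delta_j(z)^2},\qquad
     \det D^2\Psi(z)\gtrsim\sigma(z)^{-2a-2}(1+m\sigma(z)). \]
\end{corollary}

\begin{proof}
  In the normalized case, Eq.~\eqref{eq:Schur} and Proposition \ref{prop:Hess} show that $\partial_j^2\Psi(0)\gtrsim1+m$ and that the smaller eigenvalue of $D^2\Psi(0)$ is bounded below. Thus, the larger eigenvalue and the determinant are $\gtrsim1+m$. The general case follows by normalizing at $z$, since
  \[ \partial_j^2\widetilde\Psi(0)=\sigma^a\delta_j^2\,\partial_j^2\Psi(z),\qquad \det D^2\widetilde\Psi(0)=\sigma^{2a+2}\det D^2\Psi(z). \qedhere \]
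\end{proof}

\section{Strichartz estimates}

\noindent In view of Corollary \ref{cor:MA}, it remains to bound the solution in terms of $\det D^2\Psi$.

\subsection{Local bounds}

\begin{lemma}
  \label{lem:local}
  For a normalized configuration the following holds.
  \begin{enumerate}
  \item We have $|\nabla\Phi(y)-\nabla\Phi(0)|\lesssim1+m$ for all $y\in S_{3/4}$.
  \item If $\Gamma\subset S_{3/4}$ is a $C^1$ curve along which $y_1$ is nondecreasing and $y_2$ is nonincreasing, then $\int_\Gamma u^2\,ds\lesssim1$, where $ds$ denotes arc length.
  \item We have $|u(y)|^4\lesssim1+m$ for all $y\in S_{3/4}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Lemma \ref{lem:virial} with the weights $\omega_1$ and $\omega_2$, Cauchy-Schwarz, and Eq.~\eqref{eq:crit} give $\av{\omega_1\omega_2F}\lesssim1+m$. Together with Eqs.~\eqref{eq:crit} and \eqref{eq:Phi}, this shows that
  \[ \int_{S_{7/8}}|D^2\Phi|\,dy\lesssim1+m. \]
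  The function $\partial_1\Phi$ is nondecreasing in $y_1$ and nonincreasing in $y_2$. Thus, its values on $S_{3/4}$ lie between its means over the squares $\pm\left([\frac34,\frac78]\times[-\frac78,-\frac34]\right)$. By the Poincar\'e inequality on $S_{7/8}$, these means differ by $\lesssim1+m$. The same argument applies to $\partial_2\Phi$, which proves (1).

  Along $\Gamma$ we have
  \[ d(\partial_1\Phi-\partial_2\Phi)=\left[\tfrac12(\partial_1u)^2+F\right]|dy_1|+\left[\tfrac12(\partial_2u)^2+F\right]|dy_2|, \]
  and by (1) the integral of this expression is $\lesssim1+m$. Since $(1+m)u^2\lesssim1+F$ and $\Gamma$ has length at most $3$, we obtain (2).

  In particular, on each horizontal segment across $S_{3/4}$ we have $\int u^2\,dy_1\lesssim1$ and $\int(\partial_1u)^2\,dy_1\lesssim1+m$. The one-dimensional inequality $\|u\|_{L^\infty}^2\lesssim\|u\|_{L^2}\|u\|_{H^1}$ now gives (3).
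\end{proof}

\subsection{Pointwise control}
Two of the three estimates follow at once.

\begin{proof}[Proof of parts (1) and (3) of Theorem \ref{thm:main}]
  Let $z\in\R^2$ and $\sigma=\sigma(z)$. Normalizing at $z$, we infer from Lemma \ref{lem:local} and Corollary \ref{cor:lower} that
  \[ |u(z)|^4\lesssim\sigma^{-2a}(1+m\sigma),\qquad \det D^2\Psi(z)\gtrsim\sigma^{-2a-2}(1+m\sigma). \]
  If $m\sigma\leq1$, it follows that
  \[ |u(z)|^{2p+2}\lesssim\sigma^{-(p+1)a}=\sigma^{-2a-2}\lesssim\det D^2\Psi(z). \]
  For $m=0$ this holds at every point, and Corollary \ref{cor:MA} yields part (1).

  If $m=1$ and $\sigma\geq1$, we use $\frac14q_p=\frac{2a+1}{2a-1}$ to obtain
  \[ |u(z)|^{q_p}\lesssim\sigma^{\frac14(1-2a)q_p}=\sigma^{-2a-1}\lesssim\det D^2\Psi(z). \]
  Hence, $\min\{|u|^{2p+2},|u|^{q_p}\}\lesssim\det D^2\Psi$ everywhere, and part (3) follows.
\end{proof}

\subsection{Control on average}
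From now on we assume $p\leq3$, that is, $a\geq1$. Then $R$ is nonincreasing. The pointwise argument is wasteful for a massive wave packet that is much narrower than the selected rectangle. To treat such packets, we exploit the term $\av{(Zu)^2}$ in Eq.~\eqref{eq:Hess}. We set
\[ G:=|u|^{2p+2}+m|u|^{p+3},\qquad B(z):=\{z+\delta(z)y: y\in S_{1/4}\}. \]

\begin{proposition}
  \label{prop:average}
  For every configuration and every $z\in\R^2$, we have
  \[ \frac{1}{\sigma(z)}\int_{B(z)}G(z')\,dz'\lesssim\det D^2\Psi(z). \]
\end{proposition}

\begin{proof}
  Normalizing at $z$ multiplies both sides by $\sigma(z)^{2a+2}$. Thus, we may assume that the configuration is normalized and $z=0$. Let $\lambda$ be the smaller eigenvalue of $D^2\Psi(0)$. By Eq.~\eqref{eq:Schur} there exist $A,\alpha\in\R^2$ with $|A|=1$ and $Q(A,\alpha)=\lambda$. With the notation of Eq.~\eqref{eq:chi}, Proposition \ref{prop:Hess} gives
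  \begin{equation}
    \label{eq:lambda}
    1+\av{(Zu)^2}\lesssim\lambda,\qquad (1+m)\lambda\lesssim\det D^2\Psi(0).
  \end{equation}

  We straighten the vector field $Z$. On $[-\frac34,\frac34]$ we have $\chi_j\simeq\rho_j$ by Eq.~\eqref{eq:chibounds}. We set
  \[ \eta_j:=\int_0^{y_j}\frac{\rho_j}{\chi_j(s)}\,ds \]
  if $\rho_j>0$, and $\eta_j:=y_j$ if $\rho_j=0$. The map $y\mapsto\eta$ is bi-Lipschitz on $S_{3/4}$ with uniform constants. In the new coordinates, $Z=\rho_1\partial_{\eta_1}-\rho_2\partial_{\eta_2}$ is a constant vector field of length at least $1$. Let $\partial_\nu$ be the derivative along the corresponding unit vector.

  Fix a smooth cut-off $\zeta$ that is supported in the interior of $S_{3/4}$ and equals $1$ on $S_{1/4}$, and set $w:=\zeta u$. Each straight line in the direction $\nu$ corresponds to a curve as in part (2) of Lemma \ref{lem:local}. On such a line we therefore have
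  \[ \int w^6\leq\|w\|_{L^\infty}^4\int w^2\leq4\left(\int w^2\right)^2\int(\partial_\nu w)^2\lesssim\int(\partial_\nu w)^2. \]
  We integrate over all these lines and return to the coordinates $y$. Since $\int_{S_{3/4}}u^2\,dy\lesssim1$ by Lemma \ref{lem:local}, Eq.~\eqref{eq:lambda} yields
  \[ \int_{S_{1/4}}u^6\,dy\lesssim\int_{S_{3/4}}\left[(Zu)^2+u^2\right]dy\lesssim\lambda. \]
  Finally, $p\leq3$ and part (3) of Lemma \ref{lem:local} imply
  \[ G\leq(1+u^8)+m(1+u^6)\lesssim(1+m)(1+u^6) \]
  on $S_{1/4}$, and the claim follows from Eq.~\eqref{eq:lambda}.
\end{proof}

In order to integrate this bound, we need to know that the rectangles $B(z)$ cover every point with sufficient weight. This is a consequence of the convexity of $\Psi$.

\begin{lemma}
  \label{lem:cover}
  For every configuration and every $z'\in\R^2$, we have
  \[ \int_{\R^2}1_{B(z)}(z')\frac{dz}{\sigma(z)}\gtrsim1. \]
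\end{lemma}

\begin{proof}
  By Eq.~\eqref{eq:scalePsi}, the integral is unchanged by normalizing at $z'$. Thus, we may assume that the configuration is normalized and $z'=0$. Adding an affine function to $\Phi$ adds the same function to $\Psi$ and leaves $\delta$ unchanged. Hence we may also assume that $\Phi(0)=0$ and $\nabla\Phi(0)=0$. Then $|\Phi|+|\nabla\Phi|\lesssim1+m$ on $S_{3/4}$ by Lemma \ref{lem:local}.

  Since $\Pi(\frac14)\lesssim1+m$, the minimality of $\delta(z)$ gives
  \begin{equation}
    \label{eq:upper}
    \Psi(z)\leq W(z,\tfrac12\mb 1)\lesssim1+m
  \end{equation}
  for all $z\in S_{1/4}$. On the other hand, $\Psi(0)\geq0$ by Eq.~\eqref{eq:Jensen} and $\Pi(1)=0$. Since $\Psi$ is convex, it follows that
  \begin{equation}
    \label{eq:Lip}
    |\nabla\Psi|\lesssim1+m\qquad\text{on }S_{1/8}.
  \end{equation}
  Eq.~\eqref{eq:upper} also shows that $\Psi(0)-\Phi(0)\lesssim1+m$ for every normalized configuration. By normalizing at an arbitrary point $z$, we deduce that
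  \begin{equation}
    \label{eq:gap}
    \Psi(z)-\Phi(z)-\Pi(\sigma(z))\leq CR(\sigma(z)).
  \end{equation}

  Now let $\epsilon\in(0,\frac18]$ and $z\in S_\epsilon$, and write $\sigma=\sigma(z)$. By Eq.~\eqref{eq:Lip} we have $\Psi(z)-\Phi(z)\geq-C\epsilon(1+m)$, so Eq.~\eqref{eq:gap} gives
  \[ -\Pi(\sigma)\leq CR(\sigma)+C\epsilon(1+m). \]
  If $\sigma\geq2$, the monotonicity of $R$ implies
  \[ -\Pi(\sigma)\geq R(2)\log2+R(\sigma)\log\tfrac\sigma2. \]
  Since $R(2)\gtrsim1+m$, we conclude that $\log\frac\sigma2\leq C$ if $\epsilon$ is sufficiently small. Thus, $\sigma(z)\lesssim1$ on $S_\epsilon$, with a constant that does not depend on $\epsilon$.

  Consequently, $R(\sigma(z))\gtrsim1+m$ on $S_\epsilon$. Corollary \ref{cor:lower} and Eq.~\eqref{eq:Lip} now yield
  \[ \int_{S_\epsilon}\frac{dz}{\delta_j(z)^2}\lesssim\frac{1}{1+m}\int_{S_\epsilon}\partial_j^2\Psi(z)\,dz\lesssim\epsilon. \]
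  By Chebyshev's inequality, the set of $z\in S_\epsilon$ with $\min\{\delta_1(z),\delta_2(z)\}<4\epsilon$ has measure at most $C\epsilon^3$. We fix $\epsilon=\epsilon(p,c_0)$ so small that this is less than $2\epsilon^2$. The rest of $S_\epsilon$ has measure at least $2\epsilon^2$, and each of its points $z$ satisfies $0\in B(z)$ and $\sigma(z)\lesssim1$. This proves the claim.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem \ref{thm:main}]
  By Lemma \ref{lem:cover}, Tonelli's theorem, Proposition \ref{prop:average}, and Corollary \ref{cor:MA}, we obtain
  \begin{align*}
    \int_{\R^2}G(z')\,dz'
    &\lesssim\int_{\R^2}G(z')\int_{\R^2}1_{B(z)}(z')\frac{dz}{\sigma(z)}\,dz'
    =\int_{\R^2}\frac{1}{\sigma(z)}\int_{B(z)}G(z')\,dz'\,dz \\
    &\lesssim\int_{\R^2}\det D^2\Psi(z)\,dz\leq\tfrac14(E^2-P^2). \qedhere
  \end{align*}
\end{proof}

\end{document}
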